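\documentclass[11pt,letterpaper]{article}
\usepackage{fullpage,times}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newenvironment{reminder}[1]{\medskip\noindent\textbf{Reminder of #1.}\ \itshape}{\par\medskip}

\newcommand{\F}{\mathbb{F}_2}
\newcommand{\C}{\mathbb{C}}
\newcommand{\eps}{\varepsilon}
\newcommand{\tO}{\tilde{O}}
\newcommand{\Rank}{\textsc{Rank}}
\newcommand{\Solve}{\textsc{Solve}}
\newcommand{\Parity}{\textsc{SolutionParity}}
\DeclareMathOperator{\rank}{rank}

\title{Fine-Grained Public-Key Cryptography\\ from the Worst-Case Hardness of Gaussian Elimination}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A main goal of average-case fine-grained complexity is to build one-way functions and public-key encryption from the \emph{worst-case} hardness of a natural problem in P. The known worst-case to average-case reductions for counting problems give proofs of work, but neither of these primitives.

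We obtain both from linear algebra. Either the ranks of polynomially many arbitrary $d\times d$ matrices over $\F$ can be computed in time $d^{2+\eta}$ per matrix, for every $\eta>0$, or there are (infinitely often secure) fine-grained one-way functions, pseudorandom generators, key exchange, public-key encryption and oblivious transfer. The honest parties run in time $O(d^2)$. If rank needs time $d^{\tau-o(1)}$ per matrix, then so does an attack. If $\omega>2$ and fast Gaussian elimination is optimal, it is enough to assume this for batches of $d^{c}$ matrices, for any one $c>0$.

The obstacle in prior work was that randomizing a matrix costs as much as eliminating it. We randomize a whole batch with one shared random matrix. This is a rectangular matrix product, whose cost approaches linear.

Our hypothesis is false if $\omega=2$. For algebraic algorithms over $\C$ this is the only way it can fail: we prove that deciding whether one of $m$ matrices is singular takes $\Omega(m d^{\omega})$ steps in randomized algebraic computation trees.
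\end{abstract}

\section{Introduction}

Fine-grained cryptography asks for a fixed polynomial gap between the running time of the honest parties and that of an attacker. In exchange for this modest guarantee, it hopes to use a very different kind of assumption: that a familiar polynomial time algorithm cannot be improved much in the worst case. Such a result is a win-win statement. Either the scheme is secure, or a basic problem has a faster algorithm on \emph{every} input.

The first half of this program has been successful. Fine-grained worst-case to average-case reductions are known for evaluating low-degree polynomials \cite{BRSV17}, for counting cliques \cite{GR18,BBB19}, and for the factored problems of Dalirrooyfard, Lincoln and Vassilevska Williams \cite{DLW20}; see also \cite{DLSV25}. Reductions of this kind give proofs of work \cite{BRSV18}. However, the hard problems are counting problems, and no fast way is known to sample a hard instance together with its answer. Fine-grained public-key encryption was built by LaVigne, Lincoln and Vassilevska Williams \cite{LLV19}, but from an \emph{average-case} hypothesis about Zero-$k$-Clique. The following question motivates \cite{DLW20} and is left open there: \emph{can fine-grained one-way functions or public-key encryption be based on any worst-case fine-grained hardness assumption?}

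The original candidates for such an assumption have fared badly. The average-case $k$-SUM and Zero-$k$-Clique conjectures, taken for all $k$, already imply standard one-way functions \cite{AHY25}. The worst-case $3$SUM, APSP and Zero-$k$-Clique hypotheses were recently refuted \cite{AV26}, and a refutation of the Exponential Time Hypothesis has been announced (see \cite{MIT26}).

Couteau, Melissaris and Radhika Sajith \cite{CMS26} proposed linear algebra as a foundation instead. Computing $Mb$ takes $O(d^2)$ time, while the best known way to recover $b$ takes $d^{\omega+o(1)}$ time. They obtain one-way functions if at least a $2^{-d^{a}}$ fraction of all matrices is hard, for some $a<0.32$, and key agreement from an average-case assumption about rank. From worst-case hardness they obtain only functions that need a hard matrix as auxiliary input or public advice. The difficulty is simple to state. The natural way to randomize a matrix $A$ is to replace it by $RA$ for a random $R$, and this product costs as much as solving the problem.

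This paper gets around the difficulty by amortizing, and answers the question above for a worst-case assumption about Gaussian elimination.

\subsection{The Rank problem}

All matrices are over $\F$, and $\omega$ is the exponent of matrix multiplication over $\F$, unless we say otherwise. Like Orthogonal Vectors, our problem has a list length and a dimension.

\begin{definition}
Let $c>0$ be a constant. The input to $c$-\Rank{} is a list of $m=\lceil d^c\rceil$ arbitrary $d\times d$ matrices, and the output is the list of their ranks. We say that $c$-\Rank{} \emph{requires exponent $\tau$} if for no $t<\tau$ can a randomized algorithm solve it in time $O(md^t)$, with probability $2/3$ on every input.
\end{definition}

The input has $md^2$ bits. Fast Gaussian elimination solves the problem in time $md^{\omega+o(1)}$, and we are not aware of a polynomially faster algorithm for any $c$.

\begin{definition}[Rank Hypothesis]
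There is a $\tau>2$ such that $c$-\Rank{} requires exponent $\tau$ for every $c$.
\end{definition}

The hypothesis only excludes almost linear time. It involves no distribution on inputs. It follows from the same statement about the decision problem that asks whether any matrix in the list is singular.

\subsection{Results}

\paragraph{Cryptography from the worst case.}
Call a primitive \emph{$\tau$-secure} if adversaries running in time $d^{\tau-\Omega(1)}$ have only polynomially small advantage. Definition \ref{def:secure} makes this precise. As usual, a lower bound that holds for infinitely many $d$ gives security for infinitely many $d$, and one that holds for all large $d$ gives security for all large $d$.

\begin{theorem}\label{thm:main}
If the Rank Hypothesis holds with exponent $\tau$, then there are $\tau$-secure one-way functions, pseudorandom generators, two-message key exchange, public-key encryption and semi-honest oblivious transfer. The honest algorithms are uniform, are perfectly correct, use no setup and run in time $O(d^2)$. Against time $O(d^t)$ with $2\le t<\tau$, the bound on the advantage is $d^{-\delta}$ for any $\delta<(\tau-t)/2$.
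\end{theorem}

If one believes that fast Gaussian elimination is optimal, then almost no amortization is needed. A list of $d^{0.01}$ matrices will do.

\begin{theorem}\label{thm:small}
Suppose that $\omega>2$ and that $c$-\Rank{} requires exponent $\omega$ for some $c>0$. Then the primitives of Theorem \ref{thm:main} are $\omega$-secure.
\end{theorem}

\paragraph{Worst-case to average-case reductions for search and decision problems.}
Both theorems come from one reduction. Let $M\in\F^{2d\times d}$, $a,w\in\F^{2d}$ and $b\in\F^d$ be uniform and independent. We consider three average-case problems.
\begin{itemize}
\item \emph{Inversion.} Given $(M,Mb)$, find $b'$ with $Mb'=Mb$. The advantage is the success probability.
\item \emph{Detection.} Tell $(M,Mb)$ from $(M,w)$. The advantage is the probability of accepting the first minus the probability of accepting the second.
\item \emph{Eavesdropping.} Given $(M,M^\top a,Mb)$, output $a^\top Mb$. The advantage is the success probability minus $1/2$.
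\end{itemize}
Detection asks whether a subset with XOR zero was planted among $d+1$ random vectors. Unlike the counting problems above, it can be sampled together with a witness in linear time.

Let $c$-\Solve{} be the problem of solving each of $\lceil d^c\rceil$ arbitrary $d\times d$ linear systems, or reporting that it has no solution.

\begin{theorem}\label{thm:reduction}
Fix $c,\eta>0$ and let $m=\lceil d^c\rceil$. An algorithm for any of the three problems in dimension $d$, with running time $T$ and advantage at least $\eps\ge d^{-O(1)}$, gives a worst-case algorithm for $c$-\Rank{} in the same dimension with running time
\[
\tO\!\left(m\cdot\big(T+d^{\rho(c)+\eta}\big)\cdot\eps^{-2}\right).
\]
An algorithm for Inversion also solves $c$-\Solve{} in this time. Here $\rho(c)\to2$ as $c\to\infty$, and if $\omega>2$ then $\rho(c)<\omega$ for every $c>0$.
\end{theorem}

In particular, the one-way function of Theorem \ref{thm:main} can also be based on \Solve{} in place of \Rank.

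\paragraph{One matrix suffices if only AND gates are counted.}
The same reduction gives cryptography from an assumption with no batch in it. A \emph{probabilistic circuit} is a distribution over circuits with AND, XOR and NOT gates.

\begin{theorem}\label{thm:and}
Suppose that a circuit with $s$ AND gates has advantage $\eps\ge2^{1-d}$ for one of the three problems. Then a probabilistic circuit with $O((s+d^2)\eps^{-2})$ AND gates decides whether a single $d\times d$ matrix is singular, with probability $2/3$ on every input.
\end{theorem}

\paragraph{A worst-case assumption that is necessary and sufficient.}
An eavesdropper may try to break many sessions together. Security against such attacks is \emph{equivalent} to the worst-case hardness of a problem. The input to $c$-\Parity{} is a list of $\lceil d^c\rceil$ triples $(A,v,u)$. In each, $Ax=v$ is a system of $2d$ equations in $d$ unknowns that is promised to have exactly one solution, and $u\in\F^d$. The output is the list of the bits $u^\top x$.

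\begin{theorem}\label{thm:equiv}
For every $\tau>2$ the following are equivalent.
\begin{enumerate}
\item For some $c>0$ and $t<\tau$, worst-case $c$-\Parity{} has a randomized $O(d^{c+t})$ time algorithm.
\item For some $c>0$, $t<\tau$ and constant $\eps>0$, there is an $O(d^{c+t})$ time algorithm that takes $\lceil d^c\rceil$ independent Eavesdropping instances and, for all large $d$, solves at least a $1/2+\eps$ fraction of them in expectation.
\end{enumerate}
\end{theorem}

\paragraph{The hypothesis holds for algebraic algorithms unless $\omega=2$.}
Our reduction gains from batching, so one should ask whether an algorithm for \Rank{} could gain as well. Over $\C$, no algebraic algorithm can.

\begin{theorem}\label{thm:algebraic}
For all $m\ge1$ and $d\ge6$, a randomized algebraic computation tree over $\C$ that decides whether one of $m$ given $d\times d$ matrices is singular has depth $\Omega(md^{\omega_\C})$. Here $\omega_\C$ is the exponent of matrix multiplication over $\C$.
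\end{theorem}

\paragraph{What is not proved.}
The Rank Hypothesis is not one of the traditional fine-grained hypotheses, and we do not derive it from one. Theorem \ref{thm:algebraic} is evidence for it in a different model. The hypothesis needs $\omega>2$, and the gap is small: honest time $N$ buys security $N^{\tau/2-o(1)}$, where $\tau\le\omega<2.372$ \cite{ADV25}. (A bound of $9/4$ has been announced; see \cite{CMS26}.) Finally, a reduction that preserves the running time for a \emph{single} matrix, which is the main open problem of \cite{CMS26}, remains open.

\subsection{Techniques and related work}

The average-case algorithm sees one query at a time. Each query must be uniformly distributed, but different queries may be strongly correlated. So we can use the \emph{same} random matrix $R$ for all of $A_1,\ldots,A_m$. The products $RA_1,\ldots,RA_m$ then form a single rectangular product, and by a theorem of Lotti and Romani \cite{LR83} its cost per matrix approaches $d^2$. In contrast, the proof of Theorem \ref{thm:algebraic} extracts $\Omega(m)$ \emph{disjoint} matrix products from any algebraic algorithm for the batch. By Sch\"onhage's theorem \cite{Sch81}, these cost $d^{\omega}$ each. Our results live in the gap between products that share a factor and products that do not.

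There is a second obstacle. If $A$ is singular then $RA$ is not uniform, and the average-case algorithm may say anything on it. We therefore never trust that algorithm. We ask it to predict a bit that we already know, and that is information-theoretically hidden half of the time when $A$ is singular. This is in the spirit of the protocol for graph non-isomorphism \cite{GMW91}.

The constructions themselves are not new; our contribution is their security proof. The one-way function and key exchange are those of \cite{CMS26} with a rectangular matrix. Similar encryption was used against $\mathsf{NC}^1$ adversaries in \cite{DVV16}, and the oblivious transfer follows \cite{EGL85}. Multiplying by random matrices to hide everything but the rank \cite{IK00}, reading the rank from leading minors after random preconditioning \cite{KS91}, and self-correction by random shifts \cite{BLR93} are standard. Theorem \ref{thm:algebraic} is a direct sum version of the determinantal ideal method of Andrews and Forbes \cite{AF22} and Andrews \cite{And22}.

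Vaikuntanathan and Zamir \cite{VZ25} randomize a single matrix quickly, but under assumptions that already imply standard one-way functions. Worst-case lattice assumptions give standard public-key encryption \cite{Reg09}, and Hair and Sahai \cite{HS26} recently reached NP-hard approximation factors. (They also cite a note that obtains one-way functions from a worst-case lower bound for weighted Max-Cut.) Those results give far stronger security, from assumptions that imply $\mathsf{P}\ne\mathsf{NP}$. The Rank Hypothesis is not known to imply this. Within P, square roots modulo a prime \cite{DN92} are randomly self-reducible once the prime is fixed, but the assumption then concerns the chosen prime. Our reduction randomizes the entire input.

\subsection{Organization of the Paper}

Section \ref{sec:prelim} contains preliminaries. Section \ref{sec:reduction} gives the worst-case to average-case reduction, and Section \ref{sec:crypto} derives the cryptographic results. Section \ref{sec:algebraic} proves the algebraic lower bound. Section \ref{sec:future} lists open problems.

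\section{Preliminaries}\label{sec:prelim}

Algorithms are randomized and run on a word RAM with $O(\log d)$ bit words. The notation $\tO$ hides factors polylogarithmic in $d$. Constants such as $c$ and $\delta$ are taken to be rational. Every call to an adversary with running time $T$ is stopped after $T$ steps, so we may call it on any input.

\subsection{Fine-Grained Security}

The advantage against a one-way function is the probability of finding a preimage. Against a pseudorandom generator it is the difference between the two acceptance probabilities.\footnote{The sign of this difference does not matter, as it can be found by sampling.} Against key exchange, encryption and oblivious transfer it is the probability of guessing, respectively, the key bit, a uniformly random plaintext bit, and a uniformly random bit that the receiver did not choose, minus $1/2$. In oblivious transfer we also require the receiver's choice to be statistically hidden from the sender.

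\begin{definition}\label{def:secure}
A primitive is \emph{$\tau$-secure} if for every $t<\tau$ there is a $\delta>0$ such that no $O(d^t)$ time adversary has advantage at least $d^{-\delta}$ for all large $d$.
\end{definition}

This is the infinitely-often notion, which matches the usual form of a running time hypothesis. Our reductions do not change $d$. Hence, if one assumes that every fast algorithm for \Rank{} fails at all large $d$, the same proofs bound the advantage by $d^{-\delta}$ at all large $d$. The reductions are black-box, so they also apply when the hypothesis and the adversaries are both non-uniform.

\subsection{Rectangular Matrix Multiplication}

Let $\omega(1,1,k)$ be the exponent of multiplying a $d\times d$ matrix by a $d\times\lceil d^k\rceil$ matrix.

\begin{theorem}[Lotti and Romani \cite{LR83}]\label{thm:LR}
Over any field, $\omega(1,1,k)$ is a convex function of $k$, and $\omega(1,1,k)-k\to1$ as $k\to\infty$.
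\end{theorem}

The function in Theorem \ref{thm:reduction} is $\rho(c):=\omega(1,1,1+c)-c$. It is at least $2$.

\begin{lemma}\label{lem:shared}
We have $\rho(c)\to2$ as $c\to\infty$. If $\omega>2$, then $\rho(c)<\omega$ for all $c>0$. Moreover, let $c,\eta>0$ and $m=\lceil d^c\rceil$. Given matrices $R,A_1,\ldots,A_m$ with $O(d)$ rows and columns, all products $RA_i$ can be computed in time $O(md^{\rho(c)+\eta})$. The same holds for the products $A_iR$.
\end{lemma}
\begin{proof}
The limit is Theorem \ref{thm:LR}. If $\omega>2$, pick $c'>c$ with $\rho(c')<\omega$. Since $\rho$ is convex and $\rho(0)=\omega$, we get $\rho(c)\le(1-c/c')\,\omega+(c/c')\,\rho(c')<\omega$. The products $RA_i$ are the blocks of $R\cdot[A_1|\cdots|A_m]$, which splits into $O(1)$ products of a $d\times d$ matrix by a $d\times\lceil d^{1+c}\rceil$ matrix. For $A_iR$, transpose.
\end{proof}

\subsection{Random Matrices}

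\begin{lemma}\label{lem:random}
\begin{enumerate}
\item[(a)] If $A$ has linearly independent columns and $R$ is uniform, then $RA$ is uniform.
\item[(b)] For $k\le n$, the probability that $k$ uniform vectors of an $n$-dimensional space over $\F$ are linearly independent is more than $1/4$, and is at least $1-2^{k-n}$.
\item[(c)] For uniform $M\in\F^{2d\times d}$, $a\in\F^{2d}$ and $b\in\F^d$, the triple $(M,M^\top a,b)$ is within statistical distance $2^{-d}$ of uniform.
\end{enumerate}
\end{lemma}
\begin{proof}
For (a), the linear map $R\mapsto RA$ is onto. For (b), the probability is $\prod_{i=0}^{k-1}(1-2^{i-n})$. This is at least $\prod_{j\ge1}(1-2^{-j})>0.28$, and at least $1-\sum_{i<k}2^{i-n}$. For (c), by (b) the matrix $M$ has rank $d$ except with probability $2^{-d}$, and for each such $M$ the vector $M^\top a$ is uniform.
\end{proof}

\section{Linear Algebra is Hard on Average}\label{sec:reduction}

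In this section we fix an adversary for one of the three problems, with running time $T$ and advantage at least $\eps\ge2^{1-d}$. First we use it to predict one bit about the solution of an arbitrary full rank system. Next we turn predictions into a singularity test. Finally we compute ranks and solve systems.

\subsection{Predicting One Bit}

\begin{definition}
A \emph{query} is a triple $(A,v,u)\in\F^{2d\times d}\times\F^{2d}\times\F^d$. It is \emph{proper} if $A$ has rank $d$ and $v=Ax$ for some $x$. In that case $x$ is unique, and the \emph{answer} to the query is $u^\top x$.
\end{definition}

\begin{lemma}\label{lem:trial}
There is a randomized procedure, called a \emph{trial}, that takes any query and outputs a bit. It draws a uniform matrix $R$ with $O(d)$ rows and columns, computes one matrix product with left factor $R$, calls the adversary once, and does $O(d^2)$ further bit operations. On a proper query it outputs the answer with probability at least $1/2+\eps/4$.
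\end{lemma}
\begin{proof}
We describe the trial for each of the three problems, and analyze it on a proper query with $v=Ax$.

\emph{Eavesdropping.} Draw uniform $R\in\F^{2d\times2d}$, $p\in\F^{2d}$ and $q\in\F^d$, and set
\begin{equation}\label{eq:rerandomize}
M=RA,\qquad u'=u+A^\top p,\qquad v'=R(v+Aq).
\end{equation}
Run the adversary on $(M,u',v')$ to get a bit $g$, and output $g+p^\top v+u'^\top q$.

Let $x'=x+q$, so that $v'=Mx'$. Since $A$ has rank $d$, each of $M$, $u'$ and $x'$ is uniform. They are independent because they are functions of $R$, $p$ and $q$ respectively. In a real instance the adversary receives $(M,M^\top a,Mb)$ and must output $(M^\top a)^\top b$. So Lemma \ref{lem:random}(c) gives $g=u'^\top x'$ with probability at least $1/2+\eps-2^{-d}\ge1/2+\eps/2$. When this happens the output is correct, because
\[
u'^\top x'=u^\top x+p^\top Ax+u'^\top q=u^\top x+p^\top v+u'^\top q .
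\]

\emph{Detection.} Draw a uniform bit $g$, a uniform $q\in\F^d$ and a uniform $R\in\F^{2d\times(2d+1)}$, and set
\[
A'=\begin{pmatrix}A\\ u^\top\end{pmatrix},\qquad v'=\begin{pmatrix}v\\ g\end{pmatrix}+A'q .
\]
Run the adversary on $(RA',Rv')$. Output $g$ if it accepts, and $1+g$ otherwise.

If $g=u^\top x$ then $v'=A'(x+q)$, so the adversary's input is distributed exactly as $(M,Mb)$. Suppose $g\ne u^\top x$. The only combination of the columns of $A'$ that matches the first $2d$ entries of $v'$ is $A'(x+q)$, and it differs from $v'$ in the last entry. So $[A'|v']$ has independent columns, and by Lemma \ref{lem:random}(a) the input is distributed exactly as $(M,w)$. The two cases are equally likely, so the output is correct with probability at least $1/2+\eps/2$.

\emph{Inversion.} Turn the adversary into a detector that accepts when it finds a valid preimage. A uniform $w$ lies in the image of $M$ with probability at most $2^{-d}$. So the detector has advantage at least $\eps-2^{-d}\ge\eps/2$, and the previous case applies.
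\end{proof}

The only expensive step of a trial, apart from the call to the adversary, is the product with $R$. We now share it. Fix $c,\eta>0$ and let $m=\lceil d^c\rceil$.

\begin{definition}
A \emph{round} takes $m$ queries, draws one matrix $R$, and runs a trial with this $R$ on each query. All other coins are drawn separately for each query. Different rounds use independent coins.
\end{definition}

\begin{lemma}\label{lem:round}
A round takes time $O(m(T+d^{\rho(c)+\eta}))$. For each $i$, its output on the $i$th query has the same distribution as the output of a trial run on that query alone.
\end{lemma}
\begin{proof}
The running time follows from Lemma \ref{lem:shared}. The $i$th output is a function of the $i$th query, its own coins and $R$, and $R$ is uniform.
\end{proof}

The outputs of one round may be correlated. This is harmless: we use independence only across rounds, and we use the union bound across the $m$ positions.

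\subsection{Testing Singularity}

For a $d\times d$ matrix $B$, let $\bar B$ be $B$ with $d$ zero rows appended.

\begin{lemma}\label{lem:singular}
There is a test that takes a $d\times d$ matrix $B$ and uses $O(\eps^{-2})$ trials. An invertible $B$ passes with probability at least $9/10$, and a singular $B$ passes with probability at most $3/4$.
\end{lemma}
\begin{proof}
Draw uniform $x,u\in\F^d$. Run $O(\eps^{-2})$ independent trials on the query $(\bar B,\bar Bx,u)$. The matrix passes if the majority of the outputs equals $u^\top x$.

If $B$ is invertible then the query is proper, and the claim follows from Lemma \ref{lem:trial} and the Chernoff bound.

If $B$ is singular, fix $z\ne0$ with $Bz=0$. With probability $1/2$ we have $u^\top z=1$. For such a $u$, replacing $x$ by $x+z$ leaves the query unchanged and flips $u^\top x$. So the bit $u^\top x$ is uniform given the query. The trials see only the query, and therefore $B$ passes with probability exactly $1/2$, whatever the adversary does. In total $B$ passes with probability at most $\frac12+\frac12\cdot\frac12$.
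\end{proof}

\begin{reminder}{Theorem \ref{thm:and}}
Suppose that a circuit with $s$ AND gates has advantage $\eps\ge2^{1-d}$ for one of the three problems. Then a probabilistic circuit with $O((s+d^2)\eps^{-2})$ AND gates decides whether a single $d\times d$ matrix is singular, with probability $2/3$ on every input.
\end{reminder}
\begin{proof}
Repeat the test of Lemma \ref{lem:singular} a constant number of times, and declare $B$ invertible if it passes at least $4/5$ of the tests. Each setting of the coins defines a circuit. In it every $R$ is constant, so multiplying by $R$ uses only XOR gates. The rest of a trial uses $s+O(d^2)$ AND gates, and each majority uses $O(\eps^{-2})$.
\end{proof}

\begin{lemma}\label{lem:batchsingular}
Given $m$ arbitrary $d\times d$ matrices, $O(\eps^{-2}\log d)$ rounds suffice to determine which of them are singular, with probability at least $1-1/d$.
\end{lemma}
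\begin{proof}
Repeat the test of Lemma \ref{lem:singular} $O(\log(md))=O(\log d)$ times for every matrix, again with threshold $4/5$. Perform the $j$th trial of all $m$ matrices in the $j$th round. By Lemma \ref{lem:round}, the trials of any one matrix are distributed as if it were processed alone. So it is misclassified with probability at most $1/(md)$. Take a union bound.
\end{proof}

\subsection{Computing Ranks and Solving Systems}

For $d\times d$ matrices $P$ and $Q$, let $P_r$ denote the first $r$ rows of $P$ and $Q_r$ the first $r$ columns of $Q$. The leading $r\times r$ block of $PBQ$ is $P_rBQ_r$.

\begin{lemma}\label{lem:minor}
Let $P,Q$ be uniform. If $\rank B<r$ then $P_rBQ_r$ is singular. If $\rank B\ge r$ then it is invertible with probability at least $1/16$.
\end{lemma}
\begin{proof}
The first claim is immediate. For the second, the rows of $P_rB$ are $r$ uniform vectors of the row space of $B$. By Lemma \ref{lem:random}(b) they are linearly independent with probability more than $1/4$. In that case $P_rBQ_r$ is a uniform $r\times r$ matrix, and it is invertible with probability more than $1/4$.
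\end{proof}

\begin{reminder}{Theorem \ref{thm:reduction}}
An algorithm for any of the three problems, with running time $T$ and advantage at least $\eps\ge d^{-O(1)}$, gives a worst-case algorithm for $c$-\Rank{} with running time $\tO(m(T+d^{\rho(c)+\eta})\eps^{-2})$. An algorithm for Inversion also solves $c$-\Solve{} in this time.
\end{reminder}
\begin{proof}
The stated properties of $\rho$ are in Lemma \ref{lem:shared}. We may assume that $d$ is large, so that $\eps\ge2^{1-d}$.

\emph{Rank.} Let the input be $B_1,\ldots,B_m$. We binary search for all ranks at once, in $O(\log d)$ stages. In a stage we hold a value $r_i$ for each $i$ and must decide whether $\rank B_i\ge r_i$. Repeat the following $O(\log d)$ times.
\begin{enumerate}
\item Draw fresh uniform $P,Q$, and compute all products $PB_iQ$ by Lemma \ref{lem:shared}.
\item For each $i$, take the leading $r_i\times r_i$ block of $PB_iQ$, and extend it by an identity block to a $d\times d$ matrix.
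\item Apply Lemma \ref{lem:batchsingular} to these $m$ matrices.
\end{enumerate}
Declare $\rank B_i\ge r_i$ if its block was found invertible at least once. By Lemma \ref{lem:minor}, the repetitions make the probability of missing this for any $i$ at most $1/d$. There are $O(\log^2d)$ uses of Lemma \ref{lem:batchsingular} in all, so the total error is $O(\log^2 d/d)$. The running time is dominated by $O(\eps^{-2}\log^3d)$ rounds.

\emph{Invertible systems.} Now suppose that the adversary solves Inversion. Consider a system $Cz=y$ with $C$ invertible, and let $\bar y$ be $y$ with $d$ zeros appended. Draw uniform $R\in\F^{2d\times2d}$ and $q\in\F^d$, and run the adversary on $(R\bar C,\,R(\bar y+\bar Cq))$. This is a uniformly distributed Inversion instance with $b=z+q$. Its preimage is unique except with probability $2^{-d}$. So adding $q$ to the output gives $z$ with probability at least $\eps/2$. Candidates are checked in $O(d^2)$ time, and $R$ can be shared by $m$ systems as before. After $O(\eps^{-1}\log d)$ repetitions, every invertible system in the list is solved with probability at least $1-1/d$.

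\emph{Arbitrary systems.} Given $m$ systems, first compute their ranks. Then draw $O(\log d)$ pairs $P,Q$, shared by all systems. For each pair and each system $Bx=y$ of rank $r$, try to solve $(P_rBQ_r)z=P_ry$ as above, after extending it by an identity block. Output $x=Q_rz$ if $Bx=y$. If no pair succeeds, report that there is no solution.

With high probability every system has a pair for which $P_rBQ_r$ is invertible and $z$ is found. For that pair $P_rB$ has rank $r$, so $P_r$ is injective on the column space of $B$. If the system is solvable, then $Bx-y$ lies in this column space, and $P_r(Bx-y)=0$. Hence $Bx=y$.
\end{proof}

\section{Cryptography from Worst-Case Hardness}\label{sec:crypto}

\subsection{The Primitives}

All of $M\in\F^{2d\times d}$, $a\in\F^{2d}$ and $b\in\F^d$ below are uniform. Every honest algorithm does $O(1)$ matrix-vector products, and so runs in time $O(d^2)$.

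\paragraph{One-way function and pseudorandom generator.}
Let $f(M,b)=(M,Mb)$. It maps $2d^2+d$ bits to $2d^2+2d$ bits.

\paragraph{Key exchange.}
Alice draws $M$ and $a$, and sends $M$ and $u=M^\top a$. Bob draws $b$ and sends $v=Mb$. The key is $a^\top v=u^\top b$.

\paragraph{Public-key encryption.}
The public key is $(M,u)$ with $u=M^\top a$, and the secret key is $a$. A bit $s$ is encrypted as $(v,z)=(Mb,\,u^\top b+s)$, and is recovered as $z+a^\top v$.

\paragraph{Oblivious transfer.}
A receiver with choice bit $e$ draws $M$ and $a$, sets $u_e=M^\top a$, draws $u_{1-e}$ uniformly, and sends $(M,u_0,u_1)$. The sender encrypts its bit $s_0$ under $(M,u_0)$ and its bit $s_1$ under $(M,u_1)$, with independent coins. The receiver decrypts $s_e$.

\begin{lemma}\label{lem:primitives}
An adversary against any of these primitives, with running time $T$ and advantage $\eps$, gives an algorithm for one of the three problems with running time $T+O(d^2)$ and advantage at least $\eps-2^{-d}$. In the oblivious transfer, the sender's views for $e=0$ and $e=1$ are within statistical distance $2^{1-d}$.
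\end{lemma}
\begin{proof}
Inverting $f$, distinguishing its output from uniform, and guessing the key are exactly Inversion, Detection and Eavesdropping.

For encryption, take an Eavesdropping instance $(M,u,v)$ with key $k$, and draw a uniform bit $z$. Then $(v,z)$ is a correctly distributed encryption of the uniform bit $z+k$ under $(M,u)$. Adding $z$ to the adversary's guess gives a guess for $k$.

For a curious receiver, use the same instance with $u_{1-e}=u$, and use $(v,z)$ as the encryption of $s_{1-e}$. Generate the receiver's secret vector, $u_e$ and the other ciphertext honestly. By Lemma \ref{lem:random}(c), this view together with $s_{1-e}=z+k$ is within distance $2^{-d}$ of the real one. Again add $z$ to the guess.

Finally, by Lemma \ref{lem:random}(c) the receiver's message is within distance $2^{-d}$ of uniform for either value of $e$.
\end{proof}

\subsection{Security}

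\begin{reminder}{Theorem \ref{thm:main}}
If the Rank Hypothesis holds with exponent $\tau$, then the primitives above are $\tau$-secure. Against time $O(d^t)$ with $2\le t<\tau$, one can take any $\delta<(\tau-t)/2$.
\end{reminder}
\begin{proof}
Suppose that an $O(d^t)$ time adversary has advantage at least $d^{-\delta}$ for all large $d$. By Lemma \ref{lem:primitives} and Theorem \ref{thm:reduction}, for all $c,\eta>0$ we can solve $c$-\Rank{} in time
\begin{equation}\label{eq:time}
\tO\!\left(m\cdot d^{\max\{t,\;\rho(c)+\eta\}+2\delta}\right).
\end{equation}
We have $2+2\delta\le t+2\delta<\tau$. Since $\rho(c)\to2$, we can choose $c$ and $\eta$ with $\rho(c)+\eta+2\delta<\tau$. Then \eqref{eq:time} contradicts the hypothesis.
\end{proof}

\begin{reminder}{Theorem \ref{thm:small}}
Suppose that $\omega>2$ and that $c$-\Rank{} requires exponent $\omega$ for some $c>0$. Then the primitives above are $\omega$-secure.
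\end{reminder}
\begin{proof}
Let $2\le t<\omega$. By Lemma \ref{lem:shared} we have $\rho(c)<\omega$. So for small enough $\eta,\delta>0$ the exponent of $d$ in \eqref{eq:time} is less than $\omega$.
\end{proof}

\subsection{Breaking Many Sessions at Once}

\begin{reminder}{Theorem \ref{thm:equiv}}
Let $\tau>2$. Worst-case $c$-\Parity{} can be solved in time $O(d^{c+t})$ for some $c$ and $t<\tau$ if and only if, for some $c$ and $t<\tau$, a $1/2+\Omega(1)$ expected fraction of $\lceil d^c\rceil$ independent Eavesdropping instances can be solved in time $O(d^{c+t})$.
\end{reminder}
\begin{proof}
An input to \Parity{} is a list of proper queries. An Eavesdropping instance $(M,u,v)$ gives the query $(M,v,u)$. Except with probability $2^{-d}$ this query is proper, and its answer is the key. So a worst-case algorithm finds all the keys with probability $2/3-o(1)$. This proves one direction.

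For the other, suppose that an algorithm handles $k=\lceil d^c\rceil$ instances in time $O(kd^t)$ and solves a $1/2+\eps$ fraction of them in expectation. Choose $c'$ and $\eta$ with $\rho(c')+\eta<\tau$, and let $m=\lceil d^{c'}\rceil$. Take an input to $(c+c')$-\Parity, pad it with proper queries, and arrange it in $k$ rows and $m$ columns.

Rerandomize every query as in \eqref{eq:rerandomize}. Use one matrix $R$ for each row, independently of the other rows, and fresh $p,q$ for each query. By Lemma \ref{lem:shared} this takes time $O(kmd^{\rho(c')+\eta})$. Within a column, the $k$ triples $(M,u',x')$ are uniform and independent. Give the instances of each column to the algorithm in a uniformly random order. By Lemma \ref{lem:random}(c) and symmetry, it returns the bit $u'^\top x'$ of any fixed query with probability at least $1/2+\eps-k2^{-d}$. As in Lemma \ref{lem:trial}, this bit gives the answer to that query.

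Repeat $O(\log d)$ times and take majorities. All answers are then correct with high probability. The total time is $\tO(km\cdot d^{\max\{t,\rho(c')+\eta\}})$, and this exponent of $d$ is less than $\tau$.
\end{proof}

\section{Batching Does Not Help Algebraic Algorithms}\label{sec:algebraic}

This section is over $\C$. An \emph{algebraic computation tree} applies $+,-,\times,\div$ to inputs, constants and earlier values, never divides by zero, and branches on whether a value is zero. A \emph{randomized} tree is a finitely supported distribution over trees that is correct with probability $2/3$ on every input. Its depth is the largest depth in the support.

For a polynomial $F$, let $L(F)$ be the number of multiplications needed to compute it without divisions, when affine combinations are free. Let $k\odot\langle r,r,r\rangle$ be the tensor of $k$ disjoint products of $r\times r$ matrices. We use three classical results; for the first two see also \cite{BCS97}.
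\begin{itemize}
\item \emph{Baur and Strassen} \cite{BS83}. All first partial derivatives of $F$ can be computed together with $3L(F)$ multiplications.
\item \emph{Sch\"onhage} \cite{Sch81}. For $r\ge2$, the border rank of $k\odot\langle r,r,r\rangle$ is at least $kr^{\omega_\C}$.
\item \emph{Borel} \cite[Theorem 10.4]{Bor91}. A connected solvable linear algebraic group acting on a nonempty projective variety has a fixed point.
\end{itemize}

Let $A_1,\ldots,A_m$ be $d\times d$ matrices of variables, and let $V_i$ be the hypersurface $\det A_i=0$. It is irreducible.

\begin{lemma}\label{lem:tree}
Suppose that a randomized tree of depth $T$ decides whether some $A_i$ is singular. Then there is a nonzero polynomial $F$ with $L(F)\le4T$ that vanishes on at least $m/3$ of the $V_i$.
\end{lemma}
\begin{proof}
In each tree of the support, follow the \emph{generic path}, which takes the zero branch exactly when the tested rational function is identically zero. Write each value on this path as a numerator and a nonzero denominator. This costs at most three multiplications per operation. Let $F$ be the product of the denominators of the computed values and the nonzero numerators of the tested values. There is at most one factor per node, so $L(F)\le4T$. Every input with $F\ne0$ follows the generic path.

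There are finitely many trees. So we can pick an input $z_0$ outside all the $V_i$ at which none of their polynomials vanishes. As $V_i$ is irreducible, we can also pick $z_i\in V_i$ at which only those polynomials vanish that vanish on all of $V_i$.

With probability at least $1/3$ a random tree is correct on both $z_0$ and $z_i$. Then the two inputs follow different paths. So $F(z_i)=0$, and $F$ vanishes on $V_i$. By linearity of expectation, some tree has this property for at least $m/3$ values of $i$.
\end{proof}

\begin{lemma}\label{lem:ideal}
Let $d\ge6$ and $r=\lfloor d/3\rfloor$. If a nonzero polynomial $F$ vanishes on $V_1,\ldots,V_k$, then $6L(F)\ge kr^{\omega_\C}$.
\end{lemma}
\begin{proof}
\emph{Degenerating $F$ to a product of minors.}
Let $G$ be the group of substitutions $A_i\mapsto P_iA_iQ_i$ for $i=1,\ldots,m$, where each $P_i$ is invertible and lower triangular and each $Q_i$ is invertible and upper triangular. It is connected and solvable, and it acts on the polynomials of degree at most $\deg F$. Let $\mathcal O$ be the set of scalar multiples of the polynomials in the orbit of $F$. Every member of $\mathcal O$ can be computed with $L(F)$ multiplications and vanishes on $V_1,\ldots,V_k$.

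Apply Borel's theorem to the closure of the orbit in projective space. It gives a nonzero polynomial $H$ in the Zariski closure of $\mathcal O$ that each element of $G$ multiplies by a scalar. This $H$ also vanishes on $V_1,\ldots,V_k$. The scalar is a character of $G$. So it equals $1$ when all $P_i$ and $Q_i$ have unit diagonal, and it is a Laurent monomial in their diagonal entries.

Let $\Delta_j$ denote the $j$th leading principal minor, with $\Delta_0=1$. A matrix whose leading principal minors are nonzero factors as $PDQ$, where $P$ and $Q$ are lower and upper triangular with unit diagonal, and $D$ is diagonal with $D_{jj}=\Delta_j/\Delta_{j-1}$. Such matrices are dense. So $H(I,\ldots,I)\ne0$, and after scaling $H$ we have
\begin{equation}\label{eq:minors}
H=\prod_{i=1}^m\prod_{j=1}^d\left(\frac{\Delta_j(A_i)}{\Delta_{j-1}(A_i)}\right)^{w_{i,j}}
\end{equation}
for some integers $w_{i,j}$. On diagonal matrices the polynomial $H$ is the monomial with exponents $w_{i,j}$. It vanishes whenever a diagonal entry of one of $A_1,\ldots,A_k$ is zero. Hence $w_{i,j}\ge1$ for all $i\le k$ and all $j$.

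\emph{Finding $k$ disjoint matrix products in $H$.}
Let $X_i,Y_i,Z_i$ be $r\times r$ matrices of new variables. Substitute $A_i=I$ for $i>k$, and
\[
A_i=\begin{pmatrix}I&X_i&0\\0&I&Y_i\\Z_i&0&I\end{pmatrix}\oplus I_{d-3r}\qquad\text{for }i\le k.
\]
For a polynomial $K$, let $\pi(K)$ be the part of the result that is trilinear in $(X_i)_i$, $(Y_i)_i$ and $(Z_i)_i$. The map $\pi$ is linear.

For $i\le k$, the leading $2r\times2r$ block of $A_i$ is triangular with unit diagonal. Its Schur complement in the leading $3r\times3r$ block is $I+Z_iX_iY_i$. So for $1\le\ell\le r$, the minor $\Delta_{2r+\ell}(A_i)$ is the $\ell$th leading principal minor of $I+Z_iX_iY_i$. As power series,
\[
\frac{\Delta_{2r+\ell}(A_i)}{\Delta_{2r+\ell-1}(A_i)}=1+(Z_iX_iY_i)_{\ell\ell}+(\text{terms of degree at least }6).
\]
All other ratios in \eqref{eq:minors} equal $1$. Therefore
\[
\pi(H)=\sum_{i=1}^k\sum_{\ell=1}^r w_{i,2r+\ell}\,(Z_iX_iY_i)_{\ell\ell}.
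\]
The weights are nonzero, so rescaling the rows of the $Z_i$ turns this into $\sum_i\operatorname{tr}(Z_iX_iY_i)$. This is the tensor $k\odot\langle r,r,r\rangle$.

\emph{Bounding the border rank.}
Let $K\in\mathcal O$. The substitution is affine. So by the theorem of Baur and Strassen, after the substitution the derivatives of $K$ in the $Z$ variables, at $Z=0$, can be computed with $3L(F)$ multiplications. The quadratic part of a product $gh$ is the product of the linear parts of $g$ and $h$, plus a linear combination of their quadratic parts. By induction, the quadratic parts of all these derivatives lie in the span of $3L(F)$ products of two linear forms in $(X,Y)$. The bilinear part of each such product has rank at most $2$. So $\pi(K)$ has tensor rank at most $6L(F)$.

Since $H$ is in the closure of $\mathcal O$ and $\pi$ is linear, $\pi(H)$ has border rank at most $6L(F)$. Sch\"onhage's theorem completes the proof.
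\end{proof}

\begin{reminder}{Theorem \ref{thm:algebraic}}
For all $m\ge1$ and $d\ge6$, a randomized algebraic computation tree over $\C$ that decides whether one of $m$ given $d\times d$ matrices is singular has depth $\Omega(md^{\omega_\C})$.
\end{reminder}
\begin{proof}
Let the depth be $T$. After renumbering the matrices, Lemmas \ref{lem:tree} and \ref{lem:ideal} give $24T\ge(m/3)\lfloor d/3\rfloor^{\omega_\C}$.
\end{proof}

\section{Future Work}\label{sec:future}

\paragraph{Removing the batch.}
Theorem \ref{thm:small} works for every $c>0$, but at $c=0$ the reduction costs $d^{\rho(0)}=d^\omega$. Does hardness of a single worst-case matrix imply the Rank Hypothesis? This would be a direct sum theorem for rank on the word RAM.

\paragraph{Matrix multiplication as the assumption.}
Section \ref{sec:algebraic} extracts matrix products from an algorithm by differentiating it. Is there a Boolean analogue? A reduction from triangle detection or matrix multiplication to \Rank{} would base public-key encryption on a traditional fine-grained hypothesis.

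\paragraph{A larger gap.}
For sparse linear systems over $\F$, checking a solution takes linear time, while the best known way to find one takes about quadratic time. A worst-case to average-case reduction for them could give a quadratic gap, and would survive a proof that $\omega=2$. Our randomization does not apply, because it destroys sparsity.

\end{document}
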